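\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem,hyperref}
\setlist[enumerate]{label=\upshape(\roman*)}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
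\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\git}{/\!\!/}

\title[An infinite series of O'Grady-type resolutions]{An infinite series of O'Grady-type resolutions from orthogonal Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a smooth complex hyperelliptic curve of any genus $g\geq 2$. We prove that a moduli space of semistable equivariant orthogonal Higgs bundles of rank $g+1$ on $C$ is a singular holomorphic symplectic variety of dimension $g(g+1)$, crepantly resolved by a single blow-up. A companion series has dimension $g(g+3)$. For $g=2$ these are the Higgs analogues of O'Grady's exceptional examples, and for $g=3$ they are the examples of Abuaf and Carini. The resolution of dimension $g(g+1)$ is a fine moduli space, obtained by allowing the quadratic form to degenerate. It is a simply connected complete hyperk\"ahler manifold, which contains the cotangent bundle of a spinor variety as a dense open subset.
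\end{abstract}
\maketitle

\section*{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\geq 2$. The moduli spaces $\cM_C(2,\OO_C)$ and $\cM_C(2,0)$ of semistable $\SL(2,\CC)$ and $\GL(2,\CC)$-Higgs bundles of degree zero are singular holomorphic symplectic varieties. They have symplectic resolutions only for $g=2$, where they are the non-compact counterparts of O'Grady's examples of dimension 6 and 10 \cite{OG10,OG6,KY,Tir}. Abuaf and Carini \cite{AC} found a second pair, of dimension 12 and 18: for $C$ hyperelliptic of genus three, both spaces become resolvable after dividing by an involution.

In all four cases the worst singularity is, up to a smooth factor, the cone of square-zero matrices in $\mathfrak{sp}(2g,\CC)$. This cone has a symplectic resolution for every $g$, but for $g\geq 4$ it no longer appears in these rank two moduli spaces or their quotients by the involution. We show that it appears in every genus once the structure group is allowed to grow with $g$.

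Assume that $C$ is hyperelliptic, with involution $\sigma$, Weierstrass points $p_1,\dots,p_{2g+2}$ and Jacobian $J$. Consider $\sigma$-equivariant $\Or(k,\CC)$-Higgs bundles $E$ such that $\sigma$ acts on each fibre $E_{p_i}$ as the reflection in a \emph{chosen} unit vector $v_i$. The semistable ones have a moduli space, which a sign invariant splits into two isomorphic parts. We denote one of them by $Y_C(k)$. The group $J[2]$ acts on it by changing an even number of the $v_i$ into $-v_i$, and we set
\[
X_C\coloneqq \big(Y_C(g+1)\times T^\ast J\big)/J[2].
\]

\begin{thmx}\label{thmA}
Let $C$ be a smooth hyperelliptic curve of genus $g\geq 2$ and let $2\leq k\leq g+1$. Then $Y_C(k)$ is a singular holomorphic symplectic variety of dimension $(k-1)(2g+2-k)$. It admits a symplectic resolution if and only if $k=g+1$.

The varieties $Y_C(g+1)$ and $X_C$, of dimension $g(g+1)$ and $g(g+3)$, are symplectically resolved by blowing up the reduced singular locus.
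\end{thmx}

The examples recalled above are the first members of these two series:

\begin{thmx}\label{thmB}
For every $g\geq 2$ there is an isomorphism $Y_C(4)\cong \cM_C(2,\OO_C)/\sigma$. Moreover:
\begin{enumerate}
\item For $g=2$ one has $Y_C(3)\cong \cM_C(2,\OO_C)$ and $X_C\cong\cM_C(2,0)$.
\item For $g=3$ the varieties $Y_C(4)$ and $X_C$ are the two quotients of \cite{AC}.
\item The fixed locus of $\sigma$ in $\cM_C(2,\OO_C)$ is irreducible in every genus.
\end{enumerate}
\end{thmx}

Part (iii) confirms an expectation of \cite[\S5]{AC}.

\subsection*{A modular interpretation}
Abuaf and Carini close their paper by asking whether their resolutions are moduli spaces, as Seshadri's desingularisation \cite{Ses} is. The answer is positive for the whole series. We allow the quadratic form $q$ on $E$ to degenerate, and regard the Higgs field as a section of $\Lambda^2E\otimes\omega_C$. A semistable object of this kind is called \emph{stable} if the $v_i$ generate it (Definition \ref{def-quadratic}).

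\begin{thmx}\label{thmC}
For $2\leq k\leq g+1$, stable quadratic Higgs bundles of rank $k$ have a smooth quasi-projective fine moduli space with two isomorphic components. One of them is a projective resolution $\tY_C(k)\to Y_C(k)$. Its exceptional locus is the divisor $D=\{\det q=0\}$, and
\[
\omega_{\tY_C(k)}\cong\OO\big((g+1-k)D\big).
\]
For $k=g+1$ this is the symplectic resolution of Theorem \ref{thmA}.
\end{thmx}

This description gives access to the global geometry of the resolution:

\begin{thmx}\label{thmD}
The holomorphic symplectic manifold $\tY_C(g+1)$ has the following properties.
\begin{enumerate}
\item Its Hitchin map is a proper surjection onto $\mathbb{A}^{g(g+1)/2}$ with Lagrangian fibres.
\item It contains as a dense open subset the cotangent bundle of the spinor variety of maximal isotropic subspaces of $\CC^{2g+2}$. In particular it is rational and simply connected.
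\item It is a connected component of a smooth moduli space of marked parabolic orthogonal Higgs bundles of rank $2g+2$. In particular it carries a complete hyperk\"ahler metric, and so does the resolution of $X_C$.
\end{enumerate}
\end{thmx}

\subsection*{Crepant resolutions for other groups}
Changing the structure group alone does not help. In genus at least two, character varieties of connected reductive groups give no resolution beyond those built from O'Grady's \cite{BS,Shu}; see also \cite{Nam}. One obstruction comes from irreducible objects with finite non-central automorphisms, which produce terminal quotient singularities. In our setting the vectors $v_i$ remove all such automorphisms. The only singularities left come from trivial summands, and $k=g+1$ is the rank at which they all become resolvable at once. The use of square-zero cones to describe O'Grady's singularities goes back to \cite{LS,KL}.

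\subsection*{Pencils of quadrics and Stokes matrices}
Invariant orthogonal bundles on hyperelliptic curves were related to pencils of quadrics by Desale--Ramanan, Ramanan and Bhosle \cite{DR,Ram,Bho}. The spinor variety in Theorem \ref{thmD} arises from a version of their correspondence. For $g=2,3$ it is the familiar $\PP^3$ or six-dimensional quadric. The Hitchin system of a related family of invariant spin bundles is studied in \cite{BHL,Hit25}.

On the Betti side we use the dictionary of Fan and Whang \cite{FW} between points on spheres, Stokes matrices and $\SL(2,\CC)$-local systems. Bundles with degenerate quadratic forms were considered in \cite{GS}. The idea of desingularising by degenerating an algebraic structure is Seshadri's.

\subsection*{The compact problem}
All our manifolds are non-compact. Carini \cite{Car} has shown that the Beauville--Mukai counterpart of the genus three construction stays singular. We do not decide whether a member of our series with $g\geq3$ is a degeneration of some other compact hyperk\"ahler manifold.

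\subsection*{Outline}
Section \ref{s-local} recalls the local model. Section \ref{s-quadratic} introduces quadratic Higgs bundles. In Section \ref{s-moduli} we obtain both $Y_C(k)$ and its resolution from one variation of GIT, and we describe the corresponding character variety. The four theorems are proved in Section \ref{s-proofs}.

\subsection*{Notation and conventions}
We work over $\CC$, and varieties are irreducible. We write $m=g+1$ and $N=2m$. The double cover is $f\colon C\to\PP^1$, with branch points $a_i=f(p_i)\neq\infty$, and we fix $x\in f^{-1}(\infty)$. Coarse moduli spaces carry their reduced structure.

\tableofcontents

\section{The local model and its resolution}\label{s-local}

A \emph{holomorphic symplectic variety} is a normal variety with rational Gorenstein singularities and a symplectic form on its regular locus. A resolution is \emph{symplectic} if the form extends to a symplectic form on it. This is equivalent to being crepant, and it holds whenever the resolution has trivial canonical bundle \cite[\S1]{AC}.

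For a symplectic vector space $(V,\omega)$ of dimension $2n$ and $0\leq r\leq n$, put
\[
\cN_{\leq r}(V)\coloneqq\{B\in\mathfrak{sp}(V)\mid B^2=0,\ \rk B\leq r\}.
\]

\begin{thm}[Square-zero cones, {\cite{KP,Pan}, \cite[\S2]{AC}}]\label{cone}
For $1\leq r\leq n$, the cone $\cN_{\leq r}(V)$ is a holomorphic symplectic variety of dimension $r(2n-r+1)$, with singular locus $\cN_{\leq r-1}(V)$. For $r=n$, the blow-up of the reduced singular locus is the cotangent bundle of the Lagrangian Grassmannian of $V$. It is a symplectic resolution with irreducible exceptional divisor.
\end{thm}

These cones will reach us through the following classical presentation.

\begin{lem}[Orthogonal Hamiltonian reduction]\label{reduction}
Let $U$ be a non-degenerate quadratic space and let $\mu\colon \Hom(U,V)\to\Lambda^2U^\ast$ send $u$ to $u^\ast\omega$. Then the reduced quotient $\mu^{-1}(0)\git\Or(U)$ is $\cN_{\leq r}(V)$, where $r=\min(\dim U,n)$.
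\end{lem}

\begin{proof}
By the first fundamental theorem of invariant theory, $u\mapsto uu^t$ is a closed immersion of $\Hom(U,V)\git\Or(U)$ into $\Sym^2V\cong\mathfrak{sp}(V)$. Now $\mu(u)=0$ means that $u$ has isotropic image. So the image of $\mu^{-1}(0)$ consists of the tensors of rank at most $\dim U$ supported on an isotropic subspace. The latter condition is $B^2=0$.
\end{proof}

\section{Quadratic Higgs bundles on hyperelliptic curves}\label{s-quadratic}

\subsection{Equivariant Higgs bundles}
We give $\omega_C$ its natural linearisation, so that $(f_\ast\omega_C)^\sigma=\omega_{\PP^1}$, and write $H^i_\sigma$ for invariant cohomology. Since the quotient curve is $\PP^1$,
\begin{equation}\label{vanishing}
H^1_\sigma(\OO_C)=0,\qquad H^0_\sigma(\omega_C)=H^0_\sigma\big(\omega_C(x+\sigma x)\big)=0 .
\end{equation}
For an equivariant bundle $F$ of degree zero, let $F^-_{p_i}$ be the $(-1)$-eigenspace of $\sigma$ in $F_{p_i}$. Equivariant Riemann--Roch \cite[Prop. 2.2]{DR} reads
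\begin{equation}\label{RR}
\chi_\sigma(F)=\rk F-\tfrac12\sum_i\dim F^-_{p_i}.
\end{equation}

Let $\cA$ be the category of equivariant Higgs bundles $(F,\theta)$ which are semistable of degree zero. It is abelian of finite length, and closed under duals and tensor products \cite{Sim92}. Its morphisms have constant rank, so taking the fibre at a point is exact. Subobjects are always taken in $\cA$. An object is \emph{trivial} if it is a direct sum of copies of $(\OO_C,0)$.

Let $\HH^i(F)$ be the invariant hypercohomology of $\theta\colon F\to F\otimes\omega_C$. Then
\begin{equation}\label{hyper}
\HH^0(F)=\Hom_\cA(\OO_C,F),\qquad \HH^2(F)=\Hom_\cA(F,\OO_C)^\ast,
\end{equation}
and the Euler characteristic of $\HH^\bullet(F)$ is $2\chi_\sigma(F)$, by Serre duality.

\begin{lem}[Trivial objects]\label{trivial}
An object $F$ of $\cA$ with $F^-_{p_i}=0$ for all $i$ is trivial.
\end{lem}

\begin{proof}
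Such an $F$ descends to a Higgs bundle $\bigoplus\OO_{\PP^1}(d_j)$ on $\PP^1$. The Higgs field takes values in $\OO_{\PP^1}(-2)$, so it kills the summands of largest degree. Semistability forces all $d_j$ to vanish, and then the Higgs field is zero.
\end{proof}

\subsection{Degenerate quadratic forms}

\begin{defn}[Quadratic Higgs bundles]\label{def-quadratic}
A \emph{quadratic Higgs bundle} consists of:
\begin{enumerate}
\item an equivariant vector bundle $E$ of degree zero;
\item a symmetric equivariant map $q\colon E\to E^\ast$;
\item a skew-symmetric equivariant map $\phi\colon E^\ast\to E\otimes\omega_C$;
\item \emph{markings} $v_i\in E_{p_i}$ such that $E^-_{p_i}=\CC v_i$ and $q(v_i,v_i)=1$, for $1\leq i\leq N$.
\end{enumerate}
Its Higgs field is $\theta\coloneqq\phi q$. It is \emph{semistable} if $(E,\theta)$ belongs to $\cA$. It is \emph{stable} if moreover no proper subobject contains all the markings. It is \emph{orthogonal} if $q$ is an isomorphism.
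\end{defn}

In the orthogonal case $\phi=\theta q^{-1}$, and we recover the objects of the Introduction. Note that the Higgs bundle underlying a stable object may be decomposable.

\begin{lem}[Structure of semistable objects]\label{structure}
Let $E$ be a semistable quadratic Higgs bundle, and let $E'$ be the smallest subobject containing the markings.
\begin{enumerate}
\item The kernel of $q$ is a trivial subobject.
\item The quotient $E/E'$ is the largest trivial quotient of $E$, and $\phi$ is a section of $\Lambda^2E'\otimes\omega_C$. Thus $E'$ is a stable quadratic Higgs bundle.
\item If $E$ is stable, then $\Aut(E)=1$, and every skew-symmetric morphism $E\to E^\ast$ in $\cA$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
The dual Higgs field is $-\theta^t=q\phi$, so $q$ is a morphism in $\cA$. Its kernel contains no marking, and (i) follows from Lemma \ref{trivial}.

By the same lemma, a quotient of $E$ is trivial exactly when it kills all the markings. Let $s\colon E\to\OO_C$ be a morphism, seen as a section of $E^\ast$. Then $q\phi(s)=0$, so $\phi(s)$ lies in $H^0_\sigma(\ker q\otimes\omega_C)$. This space is zero by (i) and \eqref{vanishing}. Hence $\phi$ kills $(E/E')^\ast$, which proves (ii).

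If $E$ is stable, a morphism out of $E$ which kills the markings is zero. This applies to $h-1$ for any automorphism $h$. It also applies to a skew-symmetric $\beta$, because the functional $\beta(v_i)$ is anti-invariant and vanishes on $v_i$.
\end{proof}

We call $W\coloneqq E'/\ker(q|_{E'})$ the \emph{core} of $E$. It is stable and orthogonal.

\begin{lem}[Stable orthogonal objects]\label{cores}
Let $W$ be stable and orthogonal of rank $j$. Then $W$ is a direct sum of pairwise non-isomorphic simple objects, each containing a marking. The groups $\HH^0$ and $\HH^2$ vanish for $W$ and for $\Lambda^2W$, and
\[
\dim\HH^1(W)=2(m-j),\qquad \dim\HH^1(\Lambda^2W)=(j-1)(N-j).
\]
In particular $j\leq m$.
\end{lem}

\begin{proof}
The object $W$ has no non-zero trivial quotient, and by self-duality no non-zero trivial subobject. For any subobject $F$, the isotropic subobject $F\cap F^\perp$ contains no marking. It is therefore trivial, and so zero. Thus $W$ is semisimple. Each simple summand contains a marking by Lemma \ref{trivial}. No two are isomorphic, since $\dim W^-_{p_i}=1$.

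The vanishing follows from \eqref{hyper} and Lemma \ref{structure}(iii). The dimensions follow from \eqref{RR}, as $(\Lambda^2W)^-_{p_i}$ has dimension $j-1$.
\end{proof}

\section{Moduli spaces and character varieties}\label{s-moduli}

\subsection{A variation of GIT}
Fix $k\geq1$ and put $G=\GL(k,\CC)$. Semistable Higgs bundles of rank $k$ and degree zero with a frame at $p_1$ have a fine moduli scheme $R$. The map $R\to\cM_C(k,0)$ is a good quotient by $G$, and in particular it is affine \cite[I, Thm. 4.10; II, \S6]{Sim94}.

Framed objects have no automorphisms. Hence framed equivariant Higgs bundles are parametrised by the closed subscheme
\[
\{(y,r)\in R\times G\mid r^2=1,\ \sigma^\ast y=r\cdot y\}.
\]
The condition $\dim E^-_{p_i}=1$ is open and closed. The data $q$, $\phi$ and $v_i$ are sections of vector bundles subject to closed conditions. So framed semistable quadratic Higgs bundles have a fine moduli scheme $\cR$, affine and of finite type over $\cM_C(k,0)$. We do GIT relative to this base.

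By the Rees construction, a one-parameter subgroup of $G$ with a limit at $E\in\cR$ amounts to a decreasing filtration of $E$ by subobjects $E_a$, $a\in\mathbb{Z}$, such that
\begin{equation}\label{limit}
v_i\in E_0,\qquad q(E_a,E_b)=0\ \text{ for }a+b>0,\qquad \phi\in\sum_{a+b\geq0}(E_a\wedge E_b)\otimes\omega_C .
\end{equation}
The limit is the associated graded object. We say that $E_a/E_{a+1}$ has weight $a$, and set $w=\sum_a a\rk(E_a/E_{a+1})$.

The function $\delta=\det q_{p_1}$ on $\cR$ is a semi-invariant, which such a subgroup scales by $t^{-2w}$. Let $\mathcal{L}$ be the linearised line bundle of which $\delta$ is an invariant section. Since $q$ has constant rank along $C$, the orthogonal locus is $\{\delta\neq0\}$.

\begin{prop}[Three quotients]\label{VGIT}
\leavevmode
\begin{enumerate}
\item Two points of $\cR$ have the same image in $\cR\git G$ if and only if their cores are isomorphic.
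\item The orthogonal locus has a good quotient $Y^\pm(k)$, and $Y^\pm(k)\to\cR\git G$ is finite and bijective. The closed orbits in this locus are those of the objects
\begin{equation}\label{polystable}
W\perp(U\otimes\OO_C),
\end{equation}
where $W$ is stable orthogonal and $U$ is a non-degenerate quadratic space. The automorphism group of \eqref{polystable} is $\Or(U)$.
\item Stable objects have a fine moduli scheme $\tY^\pm(k)$. It is projective over $\cR\git G$, and $\mathcal{L}^{-1}$ descends to a relatively ample line bundle on it.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ have core $W$ of rank $j$, and put $K'=\ker(q|_{E'})$.

(i) Give $K'$, $W$ and $E/E'$ the weights $1$, $0$ and $-2$. By Lemma \ref{structure}, conditions \eqref{limit} hold. The limit is $W\oplus\OO_C^{k-j}$, with $q$ and $\phi$ zero on the second summand.

It remains to see that the orbit of this limit is closed. Consider a filtration of it satisfying \eqref{limit}. By Lemma \ref{cores}, each simple summand of $W$ has a single weight. That weight is zero, because the summand contains a non-isotropic marking. So every further limit is isomorphic to $W\oplus\OO_C^{k-j}$, and the Hilbert--Mumford criterion applies.

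(ii) If $\ker q\neq0$, give it weight $1$ and give the quotient weight $0$. The limit exists and $w>0$, so every invariant section of a positive power of $\mathcal{L}$ vanishes at $E$. Thus the $\mathcal{L}$-semistable locus is exactly $\{\delta\neq0\}$, and its quotient $Y^\pm(k)$ is projective over $\cR\git G$.

If $E$ is orthogonal, use the filtration $K'\subseteq K'^\perp\subseteq E$ with weights $1,0,-1$. The limit is orthogonal and contains $W$ as a non-degenerate summand. The complement has no marking, so the limit has the form \eqref{polystable}. This object is determined by $W$ up to isomorphism. By (i), these are the closed orbits, and $Y^\pm(k)\to\cR\git G$ is bijective, hence finite. The automorphism group is given by Lemmas \ref{structure} and \ref{cores}.

(iii) We use the numerical criterion \cite[Prop. 2.5]{King}. A point is $\mathcal{L}^{-1}$-semistable if and only if $w\geq0$ for every one-parameter subgroup with a limit. It is GIT-stable if and only if $w>0$ for every non-trivial one.

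If $E$ is stable, then $E_0=E$, so all weights are non-negative and $E$ is GIT-stable. Otherwise give $E'$ weight $0$ and $E/E'$ weight $-1$. The limit exists by Lemma \ref{structure}(ii), and $w<0$. So both GIT loci equal the stable locus. The group $G$ acts freely there by Lemma \ref{structure}(iii). By Luna's slice theorem the quotient map is a principal bundle, and the universal family descends.
\end{proof}

\subsection{Non-abelian Hodge theory}
The orbifold fundamental group of $C/\sigma$ is generated by involutions $s_1,\dots,s_N$ with the relation $s_1\cdots s_N=1$. Let $r_v$ denote the reflection in a unit vector $v$. Transporting the markings to a base point, one sees that the Betti counterpart of $Y^\pm(k)$ is
\[
B^\pm(k)\coloneqq\{(v_1,\dots,v_N)\in(\CC^k)^N\mid (v_i,v_i)=1,\ r_{v_1}\cdots r_{v_N}=1\}\git\Or(k).
\]

\begin{prop}[Simpson's theorems in equivariant form]\label{NAH}
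\leavevmode
\begin{enumerate}
\item The non-abelian Hodge correspondence is a homeomorphism $Y^\pm(k)\cong B^\pm(k)$.
\item Let $E$ be as in \eqref{polystable}. The analytic germ of $Y^\pm(k)$ at $E$ is isomorphic to the germ at the origin of the reduced quotient
\[
\{\xi\in\HH^1(\Lambda^2E)\mid[\xi,\xi]=0\in\HH^2(\Lambda^2E)\}\git\Aut(E).
\]
\item The forgetful morphism $Y^\pm(k)\to\cM_C(k,0)$ is finite.
\end{enumerate}
\end{prop}

\begin{proof}
Without $\sigma$ and the markings, (i) and (ii) are \cite[II, Thm. 7.18, Lemma 9.14]{Sim94} and \cite[II, Thm. 10.4, Prop. 10.5]{Sim94}. We check that both constructions carry the extra data.

Simpson's homeomorphism is induced by one between spaces of harmonic bundles with a unitary frame at $p_1$, and these spaces are proper over the moduli spaces. It commutes with $\sigma^\ast$ and preserves the underlying smooth orthogonal bundle. An equivariant polystable object has an invariant harmonic metric. So the homeomorphism restricts to equivariant objects, and lifts to the finite covering given by the choice of the $v_i$. By properness it descends to (i).

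The deformations of $E$ are governed by the $\sigma$-invariant part of the Dolbeault differential graded Lie algebra of $\mathfrak{so}(E)=\Lambda^2E$, because the markings deform uniquely. Simpson's formality quasi-isomorphisms are the inclusion of $\ker D'$ and its projection to cohomology. They commute with $\sigma$ and with $\Aut(E)$. The invariant part is therefore formal, and his argument gives (ii) on completed local rings. Artin approximation gives it for germs.

The morphism in (iii) is affine, so it suffices to show that it is proper. By (i) this can be checked on character varieties. The coordinate ring of $B^\pm(k)$ is generated by the products $(v_i,v_j)$. These are integral over the ring of characters of $\pi_1(C)$, since $s_is_j\in\pi_1(C)$ and $\tr(r_{v_i}r_{v_j})=k-4+4(v_i,v_j)^2$.
\end{proof}

In the Clifford algebra of $\CC^k$, with $v^2=(v,v)$, the product $\varepsilon=v_1\cdots v_N$ is an element of the spin group lying over the identity. So $\varepsilon=\pm1$, and replacing one $v_i$ by $-v_i$ changes this sign.

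\begin{defn}
We let $Y_C(k)\subseteq Y^\pm(k)$ be the open and closed subset where $\varepsilon=1$.
\end{defn}

Identify $J[2]$ in the usual way with the group of even subsets of $\{1,\dots,N\}$ modulo complement. A subset acts on $Y_C(k)$ by changing the signs of the corresponding markings. The full set acts trivially, through $-\mathrm{id}_E$, so this defines the action of $J[2]$ used in the Introduction.

\subsection{Stokes matrices}
Stable orthogonal objects correspond to representations without a trivial summand, that is, to tuples spanning $\CC^k$. They exist for every $k\leq m$. Indeed, let $e_1,\dots,e_k$ be an orthonormal basis and take
\begin{equation}\label{example}
(e_1,e_2,e_2,e_3,e_3,\dots,e_k,e_k,e_1),
\end{equation}
inserting further pairs $e_k,e_k$ before the last entry until the length is $N$. This tuple has $\varepsilon=1$.

\begin{prop}[Connectedness]\label{connected}
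For $2\leq k\leq m$, the stable locus of $Y_C(k)$ is connected.
\end{prop}

\begin{proof}
A spanning tuple is determined up to $\Or(k)$ by its Gram matrix. Equivalently, it is determined by the upper unitriangular matrix $S$ with $S+S^t=(2(v_i,v_j))_{i,j}$.

Equip $\CC^N$ with the symmetric form $S+S^t$. By Coxeter's identity, the product of the reflections in the standard basis vectors is $c=-S^{-1}S^t$. The kernel of $1-c=S^{-1}(S+S^t)$ is the radical of the form, and the quotient by the radical is $\CC^k$. So the stable locus of $B^\pm(k)$ is the set of upper unitriangular $S$ with
\begin{equation}\label{stokes}
(1-c)^2=0,\qquad\rk(1-c)=k .
\end{equation}
All these matrices $c$ are conjugate. Two invertible complex matrices $S$ are congruent as soon as the corresponding matrices $S^{-1}S^t$ are conjugate \cite[Lemma 2.1]{HS}. Hence every solution of \eqref{stokes} is congruent to the matrix $S_0$ of \eqref{example}.

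Regard $S_0$ as a bilinear form. Let $T_l$ be the space of sequences $(u_1,\dots,u_l)$ in $\CC^N$ with $S_0(u_i,u_i)=1$ and $S_0(u_i,u_j)=0$ for $i>j$. We have shown that $T_N$ surjects onto the stable locus of $B^\pm(k)$.

The fibres of $T_{l+1}\to T_l$ are the quadrics $S_0(u,u)=1$ in the fibres of a vector bundle of rank $N-l$. So this map is smooth, and hence open. A fibre is irreducible when the quadratic form has rank at least two. This condition is open. For $l\leq N-2$ it holds at the standard basis, because the last two vectors of \eqref{example} are orthogonal. By induction, $T_{N-1}$ is irreducible.

Finally, $u_N$ is determined up to sign, and the two choices have opposite $\varepsilon$. So the part of $T_N$ with $\varepsilon=1$ is isomorphic to $T_{N-1}$.
\end{proof}

\section{Proof of the main results}\label{s-proofs}

We proceed in four steps:
\begin{itemize}
\item Compute the germ of $Y_C(k)$ at every point, which gives Theorem \ref{thmA}.
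\item Use the isogeny $\SL(2)\times\SL(2)\to\SO(4)$ to prove Theorem \ref{thmB}.
\item Show that stable quadratic Higgs bundles are unobstructed and compute the canonical bundle of their moduli space, which gives Theorem \ref{thmC}.
\item Deduce Theorem \ref{thmD} from the modular description.
\end{itemize}

\subsection{Local structure and existence of a crepant resolution}

\begin{prop}[Local structure of $Y_C(k)$]\label{germ}
Let $k\geq1$ and let $E=W\perp(U\otimes\OO_C)$ be a point of $Y_C(k)$, with $\rk W=j$. Then $V\coloneqq\HH^1(W)$ is a symplectic vector space of dimension $2(m-j)$, and
\[
\big(Y_C(k),E\big)\cong\big(\CC^{(j-1)(N-j)}\times\cN_{\leq r}(V),0\big),\qquad r=\min(k,m)-j .
\]
\end{prop}

\begin{proof}
The symplectic form on $V$ is the cup product induced by $q$. We have
\[
\Lambda^2E=\Lambda^2W\oplus(W\otimes U)\oplus(\Lambda^2U\otimes\OO_C).
\]
By \eqref{vanishing}, $\HH^1(\OO_C)=0$. Together with Lemma \ref{cores}, this gives
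\[
\HH^1(\Lambda^2E)=\HH^1(\Lambda^2W)\oplus(V\otimes U),\qquad \HH^2(\Lambda^2E)=\Lambda^2U .
\]
Among the brackets of $\Lambda^2W$ and $W\otimes U$, only that of $W\otimes U$ with itself has a component in $\Lambda^2U$, and this component is contraction by $q$. So $\xi\mapsto[\xi,\xi]$ depends only on the part of $\xi$ in $V\otimes U\cong\Hom(U,V)$. There it is a non-zero multiple of the map $\mu$ of Lemma \ref{reduction}. The group $\Or(U)$ acts trivially on $\HH^1(\Lambda^2W)$. Now apply Proposition \ref{NAH}(ii) and Lemma \ref{reduction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $2\leq k\leq m$. By Proposition \ref{germ} and Theorem \ref{cone}, $Y_C(k)$ is normal with rational Gorenstein singularities. Its dimension at every point is
\[
(j-1)(N-j)+(k-j)(N-j-k+1)=(k-1)(N-k).
\]
Its regular locus is the stable locus $j=k$. This is connected by Proposition \ref{connected}, so $Y_C(k)$ is irreducible.

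The Serre duality pairing on $\HH^1(\Lambda^2E)$ defines a non-degenerate two-form on the regular locus. It is the restriction to equivariant objects of the canonical closed two-form on moduli of Higgs bundles \cite{BR}. Thus $Y_C(k)$ is a holomorphic symplectic variety. The form has weight one under the scaling of $\phi$.

By \eqref{example}, there are points with $j=k-1$. At such a point the germ is a smooth factor times $\cN_{\leq1}(V)=V/\{\pm1\}$, where $\dim V=2(m-k+1)$. If $k<m$, this germ is $\mathbb{Q}$-factorial, terminal and singular, so there is no crepant resolution.

If $k=m$, then $r=m-j=\frac12\dim V$ at \emph{every} point. Blowing up the reduced singular locus commutes with passing to analytic germs and with smooth factors. By Theorem \ref{cone}, this blow-up is a crepant resolution near each point, and hence globally.

Finally, $J[2]$ acts freely and symplectically on $Y_C(m)\times T^\ast J$, so the same conclusion holds for $X_C$.
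\end{proof}

\subsection{Rank four}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $(F,\varphi)$ be a semistable $\SL(2,\CC)$-Higgs bundle. Put $E=\mathcal{H}om(\sigma^\ast F,F)$, with the induced Higgs field and the quadratic form $q(A,A)=\det A$. Let $\sigma$ act by $A\mapsto-\adj(\sigma^\ast A)$, where $\adj$ denotes the adjugate. On $E_{p_i}=\operatorname{End}(F_{p_i})$ this is the reflection in $v_i=\mathrm{id}$. We obtain a morphism $\cM_C(2,\OO_C)\to Y^\pm(4)$, which we study on the Betti side, as in \cite{FW}.

Join $\infty$ to the points $a_i$ by disjoint arcs. They lift to $N$ paths from $\sigma x$ to $x$, which cut $C$ into two discs. So an $\SL(2,\CC)$-local system is given by its transport matrices $A_i\in\SL(2,\CC)$ along these paths, subject to
\begin{equation}\label{faces}
A_1A_2^{-1}A_3\cdots A_N^{-1}=1=A_1^{-1}A_2A_3^{-1}\cdots A_N .
\end{equation}
The $A_i$ are the transported markings. They are unit vectors in the space of $2\times2$ matrices, and changes of frame at $x$ and $\sigma x$ act through $\SL(2)\times\SL(2)\to\SO(4)$.

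The Clifford algebra of this quadratic space is faithfully represented by
\[
A\mapsto\begin{pmatrix}0&A\\ \adj A&0\end{pmatrix}.
\]
So \eqref{faces} says exactly that $v_1\cdots v_N=1$. The involution $\sigma$ reverses the paths. It therefore acts by $\adj$, which is an element of $\Or(4)$ of determinant $-1$. Hence we get a bijective morphism $\cM_C(2,\OO_C)/\sigma\to Y_C(4)$. The target is normal by Proposition \ref{germ}, so this is an isomorphism.

A closed $\SO(4)$-orbit is fixed by $\sigma$ if and only if its stabiliser $\Or(U)\subseteq\Or(4)$ contains an element of determinant $-1$. This means $U\neq0$. So the finite quotient map sends the fixed locus bijectively onto the image of the morphism $Y_C(3)\to Y_C(4)$, $E\mapsto E\perp\OO_C$. This image is irreducible by Theorem \ref{thmA}, which proves (iii).

For $g=2$ all cores have rank at most three. So $\sigma$ acts trivially, and $Y_C(3)\to Y_C(4)$ is bijective, hence an isomorphism.

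It remains to identify $X_C$. The line bundle $\eta\in J[2]$ attached to an even subset $I$ has a linearisation acting by $-1$ exactly at the $p_i$ with $i\in I$. So replacing $F$ by $F\otimes\eta$ changes the signs of these markings. Now
\[
\cM_C(2,0)=\big(\cM_C(2,\OO_C)\times T^\ast J\big)/J[2],
\]
and the involution of Abuaf and Carini is induced by $\sigma\times\mathrm{id}$ \cite[\S5]{AC}. This completes (i) and (ii).
\end{proof}

\subsection{Deformations of stable quadratic Higgs bundles}

\begin{prop}[Smoothness and transversality]\label{smooth}
For every $k\geq1$ the scheme $\tY^\pm(k)$ is smooth. The locus $D$ where $q$ degenerates is a divisor, along which $\det q$ vanishes to order one. The locus where $q$ has corank at least two has codimension at least three. In particular, stable objects have rank at most $m$.
\end{prop}

\begin{proof}
Let $E$ be stable. The markings deform uniquely. So the deformations of $E$ are governed, as in \cite{BR}, by the invariant hypercohomology of the complex
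\begin{equation}\label{complex}
\mathcal{C}\colon\quad E^\ast\otimes E\longrightarrow\Sym^2E^\ast\oplus(\Lambda^2E\otimes\omega_C),\qquad
\xi\mapsto(-q\xi-\xi^tq,\ \xi\phi+\phi\xi^t),
\end{equation}
placed in degrees $0$ and $1$. The tangent space is $\HH^1_\sigma(\mathcal{C})$, and obstructions lie in $\HH^2_\sigma(\mathcal{C})$.

Let $K=\ker q$. Let $\mathcal{C}'\subseteq\mathcal{C}$ be the subcomplex in which sections of $\Sym^2E^\ast$ are required to restrict to zero on $K_x$ and on $K_{\sigma x}$. There is an exact sequence
\begin{equation}\label{sequence}
\HH^1_\sigma(\mathcal{C})\to\Sym^2K_x^\ast\to\HH^2_\sigma(\mathcal{C}')\to\HH^2_\sigma(\mathcal{C})\to0 .
\end{equation}
We claim that $\HH^2_\sigma(\mathcal{C}')=0$. By Serre duality, an element of its dual is a pair
\[
\psi\in H^0_\sigma\big(\Sym^2E\otimes\omega_C(x+\sigma x)\big),\qquad\beta\in H^0_\sigma(\Lambda^2E^\ast),
\]
satisfying $\psi q=\phi\beta$. Then $q\phi\beta=q\psi q$ is symmetric, so $q\phi\beta=\beta\phi q$. This says that $\beta\colon E\to E^\ast$ is a morphism in $\cA$. By Lemma \ref{structure}(iii), $\beta=0$.

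It follows that $\psi q=0$, so $\psi$ is a section of $\Sym^2K\otimes\omega_C(x+\sigma x)$. Since $K$ is trivial, \eqref{vanishing} gives $\psi=0$. This proves the claim.

By \eqref{sequence}, $E$ is unobstructed and the tangent space surjects onto $\Sym^2K_x^\ast$. Near $E$, split the universal form at $x$ into a non-degenerate part and a form $q'$ of size $\rk K$ vanishing at $E$. The surjectivity says that $q'$ is a submersion to the space of symmetric matrices. This gives the statements about $D$. In particular orthogonal objects are dense, and the bound on the rank follows from Lemma \ref{cores}.
\end{proof}

\begin{prop}[Canonical bundle]\label{canonical}
The canonical bundle of $\tY^\pm(k)$ is $\OO((m-k)D)$.
\end{prop}

\begin{proof}
Let $\cE$ be the universal bundle, and let $\lambda$ denote the determinant of invariant cohomology along $C$. The complex \eqref{complex} has hypercohomology only in degree one. Serre duality gives $\lambda(\Lambda^2\cE\otimes\omega_C)\cong\lambda(\Lambda^2\cE^\ast)$. So the canonical bundle is
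\[
\lambda(\cE^\ast\otimes\cE)\otimes\lambda(\Sym^2\cE^\ast)^{-1}\otimes\lambda(\Lambda^2\cE^\ast)^{-1}
\cong\lambda(\cE^\ast\otimes\cE)\otimes\lambda(\cE^\ast\otimes\cE^\ast)^{-1}.
\]
This equals $\lambda(\cE^\ast\otimes\mathcal{Q})^{-1}$, where $\mathcal{Q}$ is the cokernel of the injection $q\colon\cE\to\cE^\ast$.

By Proposition \ref{smooth}, we may discard the locus of corank at least two. Then $\mathcal{Q}$ is a line bundle on $C\times D$, and its restriction to each copy of $C$ is the trivial object $K^\ast$. So the invariant derived direct image of $\cE^\ast\otimes\mathcal{Q}$ is the push-forward of a perfect complex on $D$. Its rank is $\chi_\sigma(E^\ast)=k-m$, by \eqref{RR}. Its determinant is therefore $\OO((k-m)D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Stable orthogonal objects form a dense open subset of both $\tY^\pm(k)$ and $Y^\pm(k)$. The first space is smooth, and the second is finite over $\cR\git G$. So the closure of the graph of the resulting birational map is finite and birational over $\tY^\pm(k)$, and hence isomorphic to it. We get a projective birational morphism $\tY^\pm(k)\to Y^\pm(k)$.

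By Proposition \ref{VGIT}, this morphism sends $E$ to the orthogonal sum of its core and a trivial object. So $D$ is the preimage of the singular locus. We let $\tY_C(k)$ be the preimage of $Y_C(k)$. Its canonical bundle is given by Proposition \ref{canonical}.

For $k=m$ the canonical bundle is trivial, so $\tY_C(m)$ is a crepant resolution. It is therefore isomorphic in codimension one to the blow-up of Theorem \ref{thmA}. On the blow-up, the negative of the irreducible exceptional divisor is relatively ample. On $\tY_C(m)$ the same holds for $-D$, by Proposition \ref{VGIT}(iii), since $\OO(D)=\mathcal{L}$. The two resolutions are thus the relative $\operatorname{Proj}$ of the same algebra.
\end{proof}

\subsection{Global geometry of the resolution}
From now on we write $Y=Y_C(m)$ and $\tY=\tY_C(m)$. Put $n=\binom m2$, so that $\dim\tY=2n$.

\begin{proof}[Proof of Theorem \ref{thmD}(i)]
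On the orthogonal locus, and hence everywhere, the characteristic polynomial of $\theta$ has only coefficients $h_j\in H^0_\sigma(\omega_C^{2j})$ of even degree. Let $z$ be the coordinate on $\PP^1$, and choose a local coordinate $t_i$ at $p_i$ with $t_i^2=z-a_i$.

Write $\theta=\Theta(t_i)\,dt_i$. By equivariance $\Theta(0)$ anticommutes with a reflection, so it has rank at most two. Hence $h_j$ vanishes to order at least $2j-2$ at $p_i$. As a differential on $\PP^1$, it therefore has at most simple poles. So the Hitchin map takes values in
\[
\bigoplus_{1\leq j\leq m/2}H^0\Big(\PP^1,\omega_{\PP^1}^{2j}\big(\textstyle\sum_i a_i\big)\Big),
\]
which has dimension $\sum_j(N-4j+1)=n$. The map is proper, by Proposition \ref{NAH}(iii) and the properness of the Hitchin map of $\cM_C(m,0)$ \cite[II, Thm. 6.11]{Sim94}.

The symplectic form of $\tY$ has weight one for a $\CC^\ast$-action, so it is exact. Holomorphic one-forms on projective manifolds are closed. Hence every projective subvariety of $\tY$ is isotropic. The components of the fibres thus have dimension exactly $n$. They are Lagrangian, and the map is surjective.
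\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}(ii)]
Let $Z\subseteq\tY$ be the closed subscheme $\phi=0$. It is projective by (i). It is non-empty, because the representation \eqref{example} is unitary.

Let $\mathcal{U}\subseteq\tY$ be the open subset of objects which stay stable when $\phi$ is replaced by zero. Explicitly, $E$ is semistable as a bundle and $H^0_\sigma(E^\ast)=0$. Any $\phi$ can be added to a point of $Z$ without destroying stability. Moreover $H^0_\sigma(\Lambda^2E^\ast)=0$ on $Z$, by Lemma \ref{structure}(iii). So $\mathcal{U}$ is a vector bundle over $Z$ with fibre $H^0_\sigma(\Lambda^2E\otimes\omega_C)$, of rank $n$ by \eqref{RR}.

It follows that $Z$ is smooth and irreducible of dimension $n$. The symplectic form has weight one, so it pairs the fibres of $\mathcal{U}$ perfectly with the tangent spaces of $Z$. Thus $\mathcal{U}\cong T^\ast Z$.

It remains to identify $Z$. For $E\in Z$, the bundle $(f_\ast E^\ast)^\sigma$ has no sections and Euler characteristic zero. So it is $\OO_{\PP^1}(-1)^m$. Its dual $F\cong\OO_{\PP^1}(1)^m$ is the sheaf of invariant sections of $E$ with at most simple poles at the $p_i$. Put $\Lambda=H^0(F(-\infty))$, which has dimension $m$.

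Near $p_i$, a section $s\in\Lambda$ has polar part $y_i(s)\,t_i^{-1}v_i$ for a scalar $y_i(s)$. The resulting map $y\colon\Lambda\to\CC^N$ is injective, since $E(-x-\sigma x)$ has no sections by semistability. The function $q(s,s)$ on $\PP^1$ has at most simple poles at the $a_i$, and vanishes twice at infinity. Therefore
\begin{equation}\label{pencil}
q(s,s)=\sum_i\frac{y_i(s)^2}{z-a_i},\qquad\sum_iy_i(s)^2=0 .
\end{equation}
So $y(\Lambda)$ is a maximal isotropic subspace of $\CC^N$. This defines a morphism from $Z$ to one of the two spinor varieties.

The subspace determines the object. Indeed, $E$ is the subsheaf of $f^\ast F=\Lambda\otimes\OO_C(x+\sigma x)$ of sections whose value at each $p_i$ is killed by $y_i$. The form $q$ is given by \eqref{pencil}. The marking $v_i$ is the value of $t_is$ at $p_i$, for any $s$ with $y_i(s)=1$. We thus have an injective morphism between smooth projective varieties of the same dimension $n$, and it is an isomorphism.
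\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}(iii)]
Fix $d>2N$. Consider the orbifold $\PP^1$ with points of order two at the $a_i$ and a point of order $d$ at $\infty$. It is the quotient of a smooth projective curve by a finite group. Let $\cP$ be the moduli space of semistable orthogonal Higgs bundles of rank $N$ on this orbifold, with the following local conditions. At the $a_i$ they are marked as before. At $\infty$ the isotropy has eigenvalues $e^{\pm2\pi i/d}$, each with multiplicity $m$.

\emph{The space $\cP$ is a complete hyperk\"ahler manifold.} The orbifold whose only special point is $\infty$ is simply connected. So a simple subquotient of degree zero without markings would be trivial, and the isotropy at $\infty$ rules this out. The proofs of Lemmas \ref{structure}(iii) and \ref{cores} then show that every object of $\cP$ is polystable and has no automorphisms.

The group of equivariant gauge transformations fixing the markings therefore acts freely on the solutions of Hitchin's equations. So $\cP$ is a smooth hyperk\"ahler quotient, as in \cite{Hit87,NS}. The function $\|\theta\|_{L^2}$ is Lipschitz for the $L^2$-metric. It is also proper, because the Hitchin map is. Hence the metric is complete. By Riemann--Roch,
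\[
\dim\cP=N(N-1)+m(m-1)-2\dim\Or(N)=2n .
\]

\emph{Parabolic description.} We use the dictionary between orbifold and parabolic bundles \cite{Bis,NS}. An object of $\cP$ is a marked equivariant orthogonal bundle $E$ on $C$, with a maximal isotropic subspace $L\subseteq E_x$ and a Higgs field with at most simple poles at $x$ and $\sigma x$. The residue at $x$ lies in $\Lambda^2L$. The parabolic degree of an invariant subbundle $F$ is
\[
\tfrac12\deg F+\tfrac1d\big(2\dim(F_x\cap L)-\rk F\big).
\]
As $d>2N$, semistability means that always $\deg F\leq0$, and that $2\dim(F_x\cap L)\leq\rk F$ whenever $\deg F=0$.

For $W$ in the regular locus $Y^{\mathrm{reg}}$, take $E=W\perp\OO_C^m$, and let $L$ be the graph of an anti-isometry $W_x\to\CC^m$. The choice of anti-isometry does not affect the isomorphism class. A subobject of $E$ has the form $W'\oplus(U'\otimes\OO_C)$, and meets $L$ in dimension at most $\min(\rk W',\dim U')$. So $(E,L)$ is semistable.

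This gives an injective morphism $Y^{\mathrm{reg}}\to\cP$ between smooth spaces of dimension $2n$. It is an open immersion into a connected component $\cP_0$. The residue vanishes on its image, and hence on all of $\cP_0$.

\emph{Identification of $\cP_0$.} For $(E,L)\in\cP_0$, the object $E$ is now a semistable orthogonal Higgs bundle in the sense of Definition \ref{def-quadratic}. Let $E'$ be as in Lemma \ref{structure}. Then $E'^\perp$ is the largest trivial subobject of $E$. It meets $L$ in zero, since a trivial line inside $L$ would destabilise. So $\rk E'\geq m$. On the other hand $E'$ is stable, so $\rk E'\leq m$ by Proposition \ref{smooth}.

Thus $\HH^0(E)$ has constant dimension $m$, and the $E'$ form a family over $\cP_0$. We get a birational morphism $\cP_0\to\tY$. It commutes with the Hitchin maps, so it is proper. A proper birational morphism between smooth varieties with trivial canonical bundles is an isomorphism. Hence $\tY\cong\cP_0$.

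Finally, changing the signs of markings is an isometry of $\cP$. So the product of this metric with a flat hyperk\"ahler metric on $T^\ast J$ descends to $(\tY\times T^\ast J)/J[2]$, which is the resolution of $X_C$.
\end{proof}

\begin{thebibliography}{Sim94}

\bibitem[AC]{AC} R. Abuaf and R. Carini, \emph{Holomorphic symplectic manifolds from semistable Higgs bundles}, arXiv:2406.00395.

\bibitem[BS]{BS} G. Bellamy and T. Schedler, \emph{Symplectic resolutions of character varieties}, arXiv:1909.12545.

\bibitem[BHL]{BHL} V. Benedetti, A. H\"oring and J. Liu, \emph{Intersection of two quadrics: modular interpretation and Hitchin morphism}, arXiv:2506.04707.

\bibitem[Bho]{Bho} U. Bhosle, \emph{Moduli of orthogonal and spin bundles over hyperelliptic curves}, Compositio Math. 51 (1984).

\bibitem[Bis]{Bis} I. Biswas, \emph{Parabolic bundles as orbifold bundles}, Duke Math. J. 88 (1997).

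\bibitem[BR]{BR} I. Biswas and S. Ramanan, \emph{An infinitesimal study of the moduli of Hitchin pairs}, J. London Math. Soc. 49 (1994).

\bibitem[Car]{Car} R. Carini, \emph{Irreducible symplectic varieties via K3-del Pezzo double covers}, arXiv:2606.18357.

\bibitem[DR]{DR} U. Desale and S. Ramanan, \emph{Classification of vector bundles of rank 2 on hyperelliptic curves}, Invent. Math. 38 (1976).

\bibitem[FW]{FW} Y.-W. Fan and J. P. Whang, \emph{Surfaces, braids, Stokes matrices, and points on spheres}, arXiv:2009.07104.

\bibitem[GS]{GS} T. G\'omez and I. Sols, \emph{Stability of conic bundles}, Internat. J. Math. 11 (2000).

\bibitem[Hit87]{Hit87} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).

\bibitem[Hit25]{Hit25} N. Hitchin, \emph{Remarks on the intersection of two quadrics}, arXiv:2506.23671.

\bibitem[HS]{HS} R. Horn and V. Sergeichuk, \emph{Canonical forms for complex matrix congruence and $\ast$congruence}, Linear Algebra Appl. 416 (2006).

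\bibitem[KL]{KL} D. Kaledin and M. Lehn, \emph{Local structure of hyperk\"ahler singularities in O'Grady's examples}, Mosc. Math. J. 7 (2007).

\bibitem[KY]{KY} Y.-H. Kiem and S.-B. Yoo, \emph{The stringy E-function of the moduli space of Higgs bundles with trivial determinant}, Math. Nachr. 281 (2008).

\bibitem[Kin]{King} A. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994).

\bibitem[KP]{KP} H. Kraft and C. Procesi, \emph{On the geometry of conjugacy classes in classical groups}, Comment. Math. Helv. 57 (1982).

\bibitem[LS]{LS} M. Lehn and C. Sorger, \emph{La singularit\'e de O'Grady}, J. Algebraic Geom. 15 (2006).

\bibitem[Nam]{Nam} G. Nam, \emph{Symplectic resolutions of moduli spaces of $G$-Higgs bundles}, arXiv:2607.24681.

\bibitem[NS]{NS} B. Nasatyr and B. Steer, \emph{Orbifold Riemann surfaces and the Yang--Mills--Higgs equations}, Ann. Scuola Norm. Sup. Pisa 22 (1995).

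\bibitem[OG99]{OG10} K. O'Grady, \emph{Desingularized moduli spaces of sheaves on a K3}, J. Reine Angew. Math. 512 (1999).

\bibitem[OG03]{OG6} K. O'Grady, \emph{A new six-dimensional irreducible symplectic variety}, J. Algebraic Geom. 12 (2003).

\bibitem[Pan]{Pan} D. Panyushev, \emph{Rationality of singularities and the Gorenstein property for nilpotent orbits}, Funct. Anal. Appl. 25 (1991).

\bibitem[Ram]{Ram} S. Ramanan, \emph{Orthogonal and spin bundles over hyperelliptic curves}, Proc. Indian Acad. Sci. Math. Sci. 90 (1981).

\bibitem[Ses]{Ses} C. S. Seshadri, \emph{Desingularisation of the moduli varieties of vector bundles on curves}, Proc. Internat. Sympos. on Algebraic Geometry (Kyoto, 1977).

\bibitem[Shu]{Shu} C. Shu, \emph{Singularities of character varieties}, arXiv:2412.03436.

\bibitem[Sim92]{Sim92} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

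\bibitem[Sim94]{Sim94} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I, II}, Publ. Math. IH\'ES 79 and 80 (1994).

\bibitem[Tir]{Tir} A. Tirelli, \emph{Symplectic resolutions for Higgs moduli spaces}, Proc. Amer. Math. Soc. 147 (2019).

\end{thebibliography}

\end{document}
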